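\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amsthm,amssymb,enumerate,geometry}
\usepackage[T1]{fontenc}
\newtheorem{Th}{Theorem}[section]
\newtheorem{Prop}[Th]{Proposition}
\newtheorem{Lemma}[Th]{Lemma}
\newtheorem{Thx}{Theorem}
\renewcommand{\theThx}{\Alph{Thx}}
\theoremstyle{definition}
\newtheorem{Def}[Th]{Definition}
\newcommand{\OK}{\mathcal{O}}
\newcommand{\BB}{\mathfrak{B}}
\newcommand{\FB}{\mathcal{F}_{\mathfrak{B}}}
\newcommand{\ga}{\mathfrak{a}}
\newcommand{\gb}{\mathfrak{b}}
\newcommand{\gd}{\mathfrak{d}}
\newcommand{\gp}{\mathfrak{p}}
\newcommand{\gq}{\mathfrak{q}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\one}{\mathbf{1}}
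\newcommand{\vep}{\varepsilon}

\title{M\"obius randomness along $\mathfrak{B}$-free integers\\
and primes in number fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $K$ be a number field with at least three infinite places, and let $h$ be a
non-zero integer of $K$. We prove that the M\"obius function $\mu(\alpha+h)$
cancels over the generators $\alpha$, ordered by height, of almost every
$\BB$-free ideal. The family $\BB$ is pairwise coprime but need not be summable,
and ``almost every'' refers to the sieve density. It follows that $\mu(\pi+h)$
has mean zero as $\pi$ runs over the generators of an \emph{arbitrary} set of
principal prime ideals of positive density. This is false over $\Z$. Every such
set also has level of distribution one, in a qualitative sense, and its shifts
obey Dickman's law. The proof combines measure rigidity for the unit group with
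a transference argument.
\end{abstract}

\tableofcontents

\section{Introduction}
\subsection{Motivation}
Sarnak \cite{Sar} proposed to study the M\"obius function $\mu$ through the
dynamics of $\mu$ and of $\mu^2$. Ara\'ujo, Dymek and Ku\l aga-Przymus
\cite{ADK} carried out the part concerning $\mu^2$ in the ring of integers $\OK$
of any number field $K$. They treat the sets
$\FB=\OK\setminus\bigcup_{\gb\in\BB}\gb$, where the ideals $\gb\in\BB$ are
pairwise coprime and $\sum1/N\gb<\infty$.

Two things lie outside that theory. One is the sign of $\mu$. The other is the
case $\sum1/N\gb=\infty$, in which $\FB$ has density zero and the Mirsky measure
is trivial. The primes are the main example of such a sparse sifted set; see
\cite{KLZ} for the associated dynamics. This paper concerns both at once: we ask
whether $\mu$ is orthogonal to the shifts of a sifted set, relative to the size
of that set.

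\paragraph{Shifted primes in $\Z$}
The estimate $\sum_{p\le x}\mu(p+2)=o(\pi(x))$ was for a long time a model case
of the parity problem. After the short interval theorem of Matom\"aki and
Radziwi\l\l\ \cite{MR}, the two-point Chowla conjecture was proved with
logarithmic weights by Tao \cite{Tao}, and without weights in \cite{OA1}. The
Poisson--Dirichlet law for $p-1$ was obtained in \cite{OA2}, and the cancellation
of $\mu(p+2)$ by L\"u, Wang and Wu \cite{LWW}; see also \cite{Lic,TP}. These are
the results closest to ours. They cannot hold for arbitrary dense sets of primes,
since one may select the primes $p$ according to the factorization of $p+2$.

\paragraph{Number fields}
Sun \cite{Sun} proved M\"obius orthogonality for nilsequences on $\OK$, and Ku\'s
\cite{Kus} studied multiplicative functions in sectors and short intervals in
$\Z[i]$. We know of no published result on the M\"obius function at shifted prime
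elements of a number field other than $\mathbb{Q}$.

\subsection{Results}
Order $\OK$ by height and suppose that the unit rank of $K$ is at least two.
Informally, we show that
\begin{center}
\emph{the factorization of $\alpha+h$ into large primes, and its parity,\\
cannot be predicted from the ideal $\alpha\OK$, even when $\alpha$ is prime.}
\end{center}
The precise statements are Theorems \ref{A}--\ref{C} in Section \ref{main}. They
are unconditional, they hold for each fixed $h$, and they need no logarithmic
averaging over scales.

The starting point is the identity $\mu(x/u+h)=\mu(x+uh)$ for a unit $u$. It turns
one shift into polylogarithmically many, and it makes the spectral measure of
$\mu$ invariant under the units. By the theorem of Einsiedler and Lindenstrauss
\cite{EL}, the only obstruction to cancellation is then a set of frequencies of
dimension zero. We remove rational frequencies by the method of \cite{MR}, and the
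others by an argument in the spirit of K\'atai \cite{Kat} and of
Bourgain, Sarnak and Ziegler \cite{BSZ}. The passage to sparse sets is a
densification argument, as in \cite{CFZ} and \cite{TZ}. Its local factors are
controlled by an idea of Romanoff \cite{Rom}.

We do not obtain rates, we do not treat unit rank $0$ or $1$, and the ordering by
height cannot be replaced in our proof by the balls used in \cite{ADK}. We make no
claim about Sarnak's conjecture for general zero entropy actions of $\OK$.

\section{Basic objects, definitions, notation}

\paragraph{Number fields and heights}
Let $d=[K:\mathbb{Q}]$, and let $U=\OK^\times$ have rank $r$. Write
$K_\infty=\prod_vK_v$, where $v$ runs over the infinite places, and
$d_v=[K_v:\R]$. For $x\in K_\infty$ put
\[
\|x\|=\max_v|x_v|,\qquad Nx=\prod_v|x_v|^{d_v},\qquad
M(x)=\prod_v\max(1,|x_v|)^{d_v}.
\]
On $\OK$, the function $M$ is the $d$-th power of the Weil height. Volume is
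normalized so that $\OK$ has covolume one, and $\E$ denotes an average.
Throughout,
\[
Y\to\infty,\qquad X=Y^{1/d},\qquad L=\log Y.
\]
Implied constants may depend on $K$ and on the data declared to be fixed.

By Dirichlet's theorem, each $x\in K_\infty^\times$ has a unit multiple which is
\emph{balanced}, meaning that $|x_v|\asymp(Nx)^{1/d}$ for all $v$. Hence a product
of balls of radii $X_v$ contains $O(1+\prod X_v^{d_v})$ points of $\OK$. Also, a
convex set $\mathcal C$ of diameter $O(Z)$, $Z\ge1$, contains
$\operatorname{vol}\mathcal C/N\ga+O(Z^{d-1})$ points of any coset of any ideal
$\ga$; cf.\ \cite[Proposition 3.1]{ADK}.

For an ideal $\gq$ let $U_\gq=\{u\in U:u\equiv1\bmod\gq\}$ and
$\cA_\gq=(\OK\setminus\{0\})/U_\gq$. For fixed $\gq$ and $b$, and for $\gd$
coprime to $\gq$, the classical count \cite[VI, \S3]{Lang} gives
\begin{equation}\label{weber}
\#\{\alpha\in\cA_\gq:\alpha\equiv b\bmod\gq,\ \gd\mid\alpha,\ N\alpha\le Z\}
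=c_\gq\frac Z{N\gd}+O\Big(\Big(\frac Z{N\gd}\Big)^{1-1/d}\Big).
\end{equation}

\paragraph{$\BB$-free integers and the sieve}
Let $\BB$ be a family of pairwise coprime non-zero proper ideals. An ideal is
\emph{$\BB$-free} if no member of $\BB$ divides it. Put
\[
V_\BB(Y)=\prod_{\gb\in\BB,\ N\gb\le Y}\Big(1-\frac1{N\gb}\Big).
\]
A composite $\gb\in\BB$ has a prime factor $\gp$ with $N\gb\ge N\gp^2$, and these
factors are distinct for distinct $\gb$. So deleting the composite members of
$\BB$ enlarges $\FB$ and multiplies $V_\BB$ by at most $\zeta_K(2)$. In our upper
bounds \emph{we may therefore assume that $\BB$ consists of prime ideals}.

The fundamental lemma of the sieve \cite[Theorem 6.9]{FI}, applied to prime ideals
with level $Z^{1/2}$, gives the following.

\begin{Lemma}\label{sieve}
Let $\mathcal C$ be convex of diameter $O(Z)$, let $t_1,\dots,t_m\in\OK$ with
$m\le6$, and let $k$ be large. Let $\mathcal Q$ be a set of prime ideals of norm at
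most $Z^{1/2k}$ not dividing $\gq$. Suppose that the $t_i$ occupy $n_\gp<N\gp$
classes modulo each $\gp\in\mathcal Q$. Then the number of
$x\in\mathcal C\cap(b+\gq)$ such that $x+t_i\notin\gp$ for all $i$ and all
$\gp\in\mathcal Q$ is
\[
(1+O(e^{-k}))\frac{\operatorname{vol}\mathcal C}{N\gq}
\prod_{\gp\in\mathcal Q}\Big(1-\frac{n_\gp}{N\gp}\Big)+O(Z^{d-1/3}).
\]
\end{Lemma}

In particular,
\begin{equation}\label{upper}
\#\{x\in\FB:\|x\|\le Z\}\ll Z^dV_\BB(Y)\qquad(X^{1/2}\le Z\le Y).
\end{equation}
The lemma also gives the Brun--Titchmarsh bound: if $N\gq=P^{o(1)}$, then each
class modulo $\gq$ contains $\ll P^d/(\varphi(\gq)\log P)$ prime elements $p$ with
$\|p\|\ll P$ and $Np\ge P^d$.

\paragraph{Stable families}
We consider families $f=(f_Y)$ of functions on non-zero ideals, and write
$f(\alpha)=f_Y(\alpha\OK)$ and $f(0)=0$. Only ideals of norm at most $Y^2$ will
occur, and the conditions below are imposed on these only.

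\begin{Def}\label{stable}
The family $f$ is \emph{stable} if $|f_Y|\le1$ and there is a sign $s\in\{\pm1\}$
such that
\[
f_Y(\gp\ga)=sf_Y(\ga)\quad\text{whenever }\gp\nmid\ga\text{ and }
N\gp\le\exp(L^{0.9}).
\]
It has \emph{zero mean} if, for all fixed $\gq$, $b$ and $c>0$,
\[
\sum_{\alpha\in\cA_\gq,\ \alpha\equiv b\bmod\gq,\ N\alpha\le cY}f(\alpha)=o(Y).
\]
\end{Def}

\paragraph{Hecke characters}
Fix $\gq$, and put $\cA=\cA_\gq$ and $\Gamma=K_\infty^\times/U_\gq$. The group
$\Gamma$ is the product of $\R$ and a compact group. A character
$\psi\in\widehat\Gamma$ has local components $z\mapsto(z/|z|)^{m_v}|z|^{it_v}$,
with $m_v\in\{0,1\}$ at real places. Put $|\psi|_v=|m_v|+|t_v|$. For $T=(T_v)$
with all $T_v\ge1$, let
\[
|T|=\prod_vT_v^{d_v},\qquad
\cX(T)=\{\psi\in\widehat\Gamma:|\psi|_v\le T_v\text{ for all }v\}.
\]
Haar measure on $\widehat\Gamma$ is normalized to be $dt$ on the line
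$\{N^{it}\}$. Let $\cP\subset\cA$ be the set of classes of prime elements
$\pi\equiv1\bmod\gq$. Distinct members of $\cP$ generate distinct ideals.

\begin{Lemma}\label{hecke}
Let $G(\psi)=\sum_{\alpha\in\cA,\,N\alpha\le Z}c(\alpha)\psi(\alpha)$.
\begin{enumerate}[(i)]
\item We have $\int_{\cX(T)}|G|^2\ll(|T|+Z)\sum|c|^2$.
\item If $|T|,Z\ll Y$ and $\cE\subset\cX(T)$ has measure $|\cE|$, then
$\int_\cE|G|^2\ll(Z+|\cE|Y^{0.51})\sum|c|^2$.
\item If $|T|\ll Y$, $\psi\in\cX(T)$ and $\exp(L^{0.8})\le y<y'\le2y\le Y$, then
\[
\sum_{\pi\in\cP,\ y<N\pi\le y'}\frac{\psi(\pi)}{N\pi}\ll L^{-100}+
\begin{cases}1/(|t|\log y)&\text{if }\psi=N^{it},\ t\ne0,\\
0&\text{if }\psi\notin\{N^{it}:t\in\R\}.\end{cases}
\]
\end{enumerate}
\end{Lemma}
\begin{proof}
(i) Let $\phi$ be the indicator of $\{z:|z_v-1|\le c_0/T_v\text{ for all }v\}$,
with $c_0$ small. Its multiplicative Fourier transform has size $\gg1/|T|$ on
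$\cX(T)$. By Plancherel,
\[
\int_{\cX(T)}|G|^2\ll|T|^2\int_\Gamma
\Big|\sum_{\alpha\in\OK\setminus\{0\}}c(\alpha)\phi(\alpha/y)\Big|^2\,d^\times y.
\]
The inner sum has $O(1+Z/|T|)$ non-zero terms. Apply Cauchy--Schwarz and unfold.

(ii) Put $k(\psi)=\sum_{\alpha\in\cA}e^{-N\alpha/Z}\psi(\alpha)$ for
$\psi\in\cX(2T)$. This vanishes unless $\psi$ is trivial on $U$. In that case it
is a bounded combination of Mellin integrals of Hecke $L$-functions of conductor
one. Move the contour to real part $1/100$. There the $L$-functions are
$\ll\prod_v(2+|\psi|_v+|\tau|)^{d_v/2}$ at height $\tau$, by the convexity bound
\cite{Rad}. Hence $k(\psi)\ll Y^{0.51}$, apart from a polar term
$O(Z/(1+t^2))$ when $\psi=N^{it}$. Duality and Schur's test for the kernel
$k(\psi\overline{\psi'})$ give the claim.

(iii) The sum is an average of sums over prime ideals, twisted by the Hecke
characters modulo $\gq$ that extend $\psi$. A pole occurs only if $\psi=N^{it}$.
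By Coleman \cite{Col}, for fixed $\gq$ these $L$-functions have no zeros of height
at most $Y$ and real part at least $1-cL^{-2/3}(\log L)^{-1/3}$. The usual contour
shift gives an error $O(L^{-100})$, and the pole contributes a multiple of
$\int_y^{y'}z^{it-1}\,dz/\log z$.
\end{proof}

\paragraph{The unit group acting on a torus}
Let $K_0$ be the maximal real subfield of $K$ if $K$ is a CM field, and let
$K_0=K$ otherwise. Let $R$ be the ring of integers of $K_0$. Then $R^\times$ has
rank $r$. If $r\ge1$, each subgroup of finite index in $R^\times$ generates
$K_0$, because only CM fields have a proper subfield of the same unit rank. So the
action of $R^\times$ on the dual torus $\widehat R$ is totally irreducible.

\begin{Th}[Einsiedler--Lindenstrauss \cite{EL}]\label{rigid}
Consider a totally irreducible $\Z^r$-action by automorphisms of a torus which is
not virtually cyclic. An ergodic invariant probability measure is either Haar
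measure or has zero entropy for every element of the action.
\end{Th}

We call a compact set \emph{thin} if it can be covered by $\rho^{-o(1)}$ balls of
radius $\rho$ as $\rho\to0$.

\begin{Lemma}\label{thin}
Let $r\ge2$. A finite $R^\times$-invariant measure on $\widehat R$ is either a
multiple of Haar measure or gives positive mass to a thin set.
\end{Lemma}
\begin{proof}
By Theorem \ref{rigid} and ergodic decomposition, the measure is the sum of a
multiple of Haar measure and a measure of zero entropy. Suppose the latter is
non-zero. Choose a unit $u\in R^\times$ with $|u_v|\ne1$ for all $v$, and a
partition of $\widehat R$ of small diameter. Apply the Shannon--McMillan--Breiman
and Egorov theorems to $u$ and to $u^{-1}$. We get a set of positive mass which,
for every $n$, meets only $e^{o(n)}$ atoms of the partition refined over the times
$-n,\dots,n$. By hyperbolicity these atoms have diameter $O(e^{-cn})$. The closure
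of this set is thin.
\end{proof}

Fix $h\in\OK\setminus\{0\}$. Let $\T$ be the dual torus of $\OK$, with pairing
$\langle\xi,\beta\rangle\in\R/\Z$. It is an $\OK$-module, and $\T[\gq]$ denotes the
set of points killed by $\gq$. Define $\varpi\colon\T\to\widehat R$ by
\[
\langle\varpi\xi,\beta\rangle=\langle\xi,h\beta\rangle\qquad(\beta\in R).
\]
On either torus $\|\cdot\|$ denotes the distance to $0$. Distinct torsion points of
orders $m$ and $m'$ are $\gg1/(mm')$ apart.

\section{Main results and their proofs}\label{main}
In the following theorems, $K$ is any number field with $r\ge2$, and
$h\in\OK\setminus\{0\}$ is fixed.

\begin{Thx}\label{A}
Let $f$ be a stable family of zero mean, for instance the M\"obius or the Liouville
function of $K$. Then, uniformly over all pairwise coprime families $\BB$,
\[
\sum_{\ga\ \BB\text{-free}}\
\Big|\sum_{\alpha\OK=\ga,\ M(\alpha)\le Y}f(\alpha+h)\Big|
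=o\big(YL^rV_\BB(Y)\big).
\]
\end{Thx}

The quantity $YL^rV_\BB(Y)$ is the sieve bound for the number of terms. For a set
$\cS$ of prime ideals let
\[
\Pi_\cS(Y)=\{\pi\in\OK:\pi\OK\in\cS,\ M(\pi)\le Y\}.
\]
For the set of all prime ideals this has $\asymp YL^{r-1}$ elements. We call $\cS$
\emph{dense} if $|\Pi_\cS(Y)|\gg YL^{r-1}$. Every set of principal prime ideals of
positive lower density is dense.

\begin{Thx}\label{B}
For every dense set $\cS$ of prime ideals,
\[
\sum_{\pi\in\Pi_\cS(Y)}\mu(\pi+h)=o(|\Pi_\cS(Y)|).
\]
\end{Thx}

\begin{Thx}\label{C}
Let $\cS$ be a dense set of prime ideals, and put $\Pi=\Pi_\cS(Y)$.
\begin{enumerate}[(i)]
\item Fix $\theta>0$. Let $\mathcal D$ be the set of ideals of norm at most
$Y^{1-\theta}$ all of whose prime factors have norm at least $Y^\theta$. Then
\[
\sum_{\gd\in\mathcal D}\Big|\#\{\pi\in\Pi:\pi\equiv-h\bmod\gd\}
-\frac{|\Pi|}{N\gd}\Big|=o(|\Pi|).
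\]
\item Fix $\tau\ge1$. The proportion of $\pi\in\Pi$ such that all prime factors of
$\pi+h$ have norm at most $Y^{1/\tau}$ tends to Dickman's function $\varrho(\tau)$.
\end{enumerate}
\end{Thx}

Theorems \ref{B} and \ref{C} are deduced from Theorem \ref{A} in Section
\ref{primes}. In the rest of this section, $f$ is a stable family of zero mean.

\subsection{Cancellation in short boxes}
Fix $\gq$ and $b$, and put $a=f\cdot\one_{b+\gq}$. If $\pi\in\cP$,
$N\pi\le\exp(L^{0.9})$ and $\pi\nmid\beta$, then $a(\pi\beta)=sa(\beta)$. Fix also
$W\in C_c^\infty(0,\infty)$, and let
\[
\Phi(\psi)=\frac1Y\sum_{\alpha\in\cA}a(\alpha)W(N\alpha/Y)\psi(\alpha).
\]
The next proof follows the scheme of \cite{MR}.

\begin{Lemma}\label{ladder}
$\displaystyle\lim_{H\to\infty}\limsup_{Y\to\infty}\sup_{|T|\le Y/H}
\int_{\cX(T)}|\Phi|^2=0$.
\end{Lemma}
\begin{proof}
\emph{Factorization.} Let $I=(P,Q]$ with $Q\le\exp(L^{0.9})$, and suppose that
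$\cL=\sum_{\pi\in\cP,\,N\pi\in I}1/N\pi\ge1$. Given a step $\delta\in(0,1)$, cut
$I$ into consecutive pieces $I\cap(y,(1+\delta)y]$. Put
\[
A_y(\psi)=\sum_{\substack{\pi\in\cP\\ N\pi\in I\cap(y,(1+\delta)y]}}
\frac{\psi(\pi)}{N\pi},\qquad
B_y(\psi)=\frac yY\sum_{\beta\in\cA}a(\beta)W(yN\beta/Y)\psi(\beta),
\]
and $\Phi_I=(s/\cL)\sum_yA_yB_y$. Let $\omega(\alpha)$ and $\omega_2(\alpha)$ count
the $\pi\in\cP$ with $N\pi\in I$ such that $\pi\mid\alpha$ and $\pi^2\mid\alpha$,
respectively. The coefficients of $Y(\Phi-\Phi_I)$ are supported on
$N\alpha\ll Y$, and they are
\[
\ll|\omega/\cL-1|+(\delta\omega+\omega_2)/\cL.
\]
By \eqref{weber}, the sums of $(\omega-\cL)^2$ and of $\omega_2^2$ over this range
are $O(Y\cL)$ and $O(Y)$. So Lemma \ref{hecke}(i) gives
\begin{equation}\label{TK}
\int_{\cX(T)}|\Phi-\Phi_I|^2\ll\cL^{-1}+\delta^2.
\end{equation}

\emph{Levels.} Level $j$ is the interval $I_j=(P_j,Q_j]$, where
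\[
\log P_j=e^{j^3},\qquad\log Q_j=e^{j^3+j^2},
\]
with step $1/j$. It has $\cL\asymp j^2$ and $O(n_j)$ pieces, where $n_j=j\log Q_j$.
Let $j_0$ be the largest index with $Q_{j_0}\le H$. Let $J$ be the largest index
with $Q_J\le\exp(L^{1/2})$; then $P_J\ge\exp(L^{2/5})$ for large $Y$.

Put $\theta_j=1/5-1/j$. Call $\psi$ \emph{$j$-good} if
$|A_y(\psi)|\le y^{-\theta_j}$ for all pieces $y$ of level $j$. For $j_0\le j\le J$,
let $\cE_j$ be the set of $\psi\in\cX(T)$ whose first good level in this range is
$j$. Let $\cE_*$ be the rest of $\cX(T)$. On $\cE_j$ we replace $\Phi$ by
$\Phi_{I_j}$. By \eqref{TK}, the total cost is $O(\sum_{j\ge j_0}j^{-2})=O(1/j_0)$.

\emph{The first level.} Here $y\le H$, so $\int_{\cX(T)}|B_y|^2\ll1$ by Lemma
\ref{hecke}(i). Hence
$\int_{\cE_{j_0}}|\Phi_{I_{j_0}}|^2\ll n_{j_0}^2P_{j_0}^{-1/5}\ll1/j_0$.

\emph{The levels $j>j_0$.} Take a piece $y$ of level $j$ and a piece $y_1$ of level
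$j-1$. Put $\ell=\lceil\log y/\log y_1\rceil$, so that $y\le y_1^\ell\le yy_1$. The
polynomial $A_{y_1}^\ell B_y$ is supported on $N\alpha\le Z$, where
$Z\asymp2^\ell y_1Y$. Its coefficients are $\ll\ell!\,g(\alpha)/Y$, where $g(\alpha)$
counts the divisors of $\alpha$ composed of primes from the piece $y_1$. Expanding
the square, we get
\[
\sum_{N\alpha\le Z}g(\alpha)^2\ll Z\prod_{y_1<N\pi\le2y_1}(1+O(1/N\pi))\ll Z.
\]
Thus $\int_{\cX(T)}|A_{y_1}^\ell B_y|^2\ll(2^\ell\ell!\,y_1)^2$. Over the part of
$\cE_j$ where $|A_{y_1}|>y_1^{-\theta_{j-1}}$, we therefore have
\[
\int|A_yB_y|^2\le y^{-2\theta_j}y_1^{2\ell\theta_{j-1}}\int|A_{y_1}^\ell B_y|^2
\ll y^{-2/j^2}y_1^3(2^\ell\ell!)^2\ll y^{-1/j^2}.
\]
The last step uses $\log y_1\le e^{j-2j^2}\log y$ and
$\ell\log2\ell\ll j^3e^{-(j-1)^3}\log y$. These parts cover $\cE_j$ as $y_1$ varies,
so
\[
\int_{\cE_j}|\Phi_{I_j}|^2\ll n_j^2n_{j-1}P_j^{-1/j^2}\ll j^{-2}.
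\]

\emph{The set $\cE_*$.} For a piece $y$ of level $J$ take
$\ell=\lceil L/\log y\rceil\le L^{3/5}+1$. By Lemma \ref{hecke}(i),
$\int_{\cX(T)}|A_y|^{2\ell}\ll(2^\ell\ell!)^2=Y^{o(1)}$. Every $\psi\in\cE_*$ has
$|A_y(\psi)|>y^{-1/5}$ for some such $y$. Hence $|\cE_*|\le Y^{2/5+o(1)}$.

Now use $I=(\exp(L^{0.8}),\exp(L^{0.9})]$ with step $1/j_0$, so that
$\cL\asymp\log L$. The error \eqref{TK} is $O(j_0^{-2})+o(1)$. Lemma
\ref{hecke}(ii) gives $\int_{\cE_*}|B_y|^2\ll1$. Remove from $\cE_*$ the segment
$\{N^{it}:|t|\le j_0^2\}$. On what is left, Lemma \ref{hecke}(iii) and Minkowski's
inequality give
\[
\|\Phi_I\|_{L^2}\ll\frac1\cL\sum_y\Big(L^{-100}+\frac1{j_0^2\log y}\Big)
\ll\frac1{j_0}+o(1).
\]
On the segment itself $\Phi\to0$ uniformly, by the zero mean condition and partial
summation. The total is $O(1/j_0)+o(1)$, and $j_0\to\infty$ with $H$.
\end{proof}

\begin{Prop}\label{short}
Fix $\eta>0$. Uniformly over $X_v\ge X^\eta$ with $\prod X_v^{d_v}\asymp Y$,
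\[
\lim_{H\to\infty}\limsup_{Y\to\infty}\
\E_{\alpha\in\OK,\,|\alpha_v|\le X_v}
\big|\E_{\beta\in\OK,\,\|\beta\|\le H^2}\,a(\alpha+\beta)\big|^2=0.
\]
\end{Prop}
\begin{proof}
At a cost of $O(\vep)$ we restrict to $\alpha$ with $|\alpha_v|\ge\vep X_v$ for all
$v$. Choose $W$ so that $W(Ny/Y)=1$ on the region
$\vep X_v/4\le|y_v|\le4X_v$. Put $T_v=X_v/H$ and
$\phi(z)=\prod_v\phi_v(T_v(z_v-1))$, where the $\phi_v\ge0$ are fixed smooth bump
functions. The function
\[
S(y)=\sum_{\gamma\in\OK\setminus\{0\}}a(\gamma)W(N\gamma/Y)\phi(\gamma/y)
\]
is defined on $\Gamma$. For every $A$, its Fourier transform is
\[
\ll_A\frac Y{|T|}\,|\Phi(\psi)|\prod_v(1+|\psi|_v/T_v)^{-A},
\]
and $Y/|T|\asymp H^d$. Apply Lemma \ref{ladder} on $\cX(\sqrt H\,T)$, and Lemma
\ref{hecke}(i) on its dyadic dilates. By Plancherel,
$H^{-2d}\int_\Gamma|S|^2\to0$ as $Y\to\infty$ and then $H\to\infty$. The region
above maps $O_\vep(1)$-to-one to $\Gamma$, so the mean square of $H^{-d}S$ over it
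tends to zero too.

As a function of $y$, the term $\phi(\gamma/y)$ is supported within $O(H)$ of
$\gamma$. Its Lebesgue integral is $(c+o(1))N\gamma/|T|$, with $c>0$. So the
average of $S$ over $\|y-\alpha\|\le H^2$ equals
\[
\frac{cN\alpha}{|T|}\Big(\E_{\|\beta\|\le H^2}\,a(\alpha+\beta)+O_\vep(1/H)+o(1)\Big).
\]
Since $N\alpha/|T|\asymp_\vep H^d$, the result follows from Cauchy--Schwarz on
averaging over $\alpha$.
\end{proof}

\subsection{Dilates of thin sets}
Consider the unramified principal prime ideals of degree one that do not divide $h$
and have norm in $[P^d,(2P)^d)$. Let $\cP_P$ contain one balanced generator of each.
Then $|\cP_P|\asymp P^d/\log P$. For $p\in\cP_P$, the norm $Np$ is a rational prime
and $hR+p\OK=\OK$. Hence $\varpi$ is injective on $\T[p]$.

\begin{Lemma}\label{dilates}
Let $\Xi\subset\T$ be a compact set with no torsion points such that $\varpi\Xi$ is
thin. As $P\to\infty$:
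\begin{enumerate}[(i)]
\item $(\Xi-\Xi)\cap\T[p]=\{0\}$ for all but $P^{o(1)}$ primes $p\in\cP_P$;
\item $\sup_{\theta\in\T}\#\{p\in\cP_P:\theta\in p\Xi\}=o(|\cP_P|)$.
\end{enumerate}
\end{Lemma}
\begin{proof}
(i) An exceptional $p$ yields a point of order $Np$ in the thin set
$\varpi\Xi-\varpi\Xi$. Points obtained from different norms are $\gg P^{-2d}$ apart,
and each norm occurs at most $d$ times.

(ii) Suppose that, for a sequence of $P$, there are $\theta\in\T$ and
$A\subset\cP_P$ with $|A|\gg|\cP_P|$ such that $\theta=p\xi_p$ with $\xi_p\in\Xi$
for all $p\in A$. Cover $\varpi\Xi$ by $P^{o(1)}$ balls of radius $\rho=P^{-d-10}$.
Assign each $p\in A$ to a ball containing $\varpi\xi_p$. After discarding at most
half of $A$, we may assume that each ball in use receives at least $\delta P^d$
primes, where $\delta=P^{-o(1)}$ and $\delta\to0$.

\emph{Step 1. If $\zeta$ is the centre of a ball in use, there is a positive integer
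$n=P^{o(1)}$ such that $\|n\theta\|,\|n\zeta\|\le P^5\rho$.}

Put $D=\delta^{-10}$. Some box of side $D$ contains a set $A'$ of $\gg\delta D^d$
primes assigned to this ball.

If $K_0=K$, then $\varpi\xi=h\xi$. So $p\zeta=h\theta+O(P\rho)$ for $p\in A'$. Take
distinct $p,p'\in A'$. Then $(p-p')\zeta=O(P\rho)$, and $n=N(h(p-p'))$ works.

If $K$ is CM, then for $p\in A'$ and $\beta\in R$ with $\|\beta\|\le P^{o(1)}$ we have
\begin{equation}\label{quad}
\langle\theta,h\bar p\beta\rangle=\langle\varpi\xi_p,p\bar p\beta\rangle
=\langle\zeta,p\bar p\beta\rangle+O(P^{2+o(1)}\rho).
\end{equation}
By Cauchy--Schwarz, $A'$ contains $\gg\delta^4D^{3d}$ quadruples
$p,p+x,p+y,p+x+y$. Only $O(D^{3d-1})$ of them have $x\bar y+\bar xy=0$. Choose one
with $\kappa=x\bar y+\bar xy\ne0$. Taking the second difference of \eqref{quad} gives
$\|\kappa\zeta\|\le P^{2+o(1)}\rho$. Now \eqref{quad}, with $\kappa\beta$ in place of
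$\beta$, gives
\[
\langle\theta,h\kappa\bar p\beta\rangle=O(P^{4+o(1)}\rho)\qquad(p\in A').
\]
An affine $K_0$-line contains only $O(D^{d/2})$ points of the box. So $A'-A'$
contains elements $x_1,x_2$ that are independent over $K_0$. The lattice
$h\kappa(\bar x_1R+\bar x_2R)$ has index $n_1=P^{o(1)}$ in $\OK$, and its generators
have size $P^{o(1)}$. Hence $\|n_1\theta\|\le P^{4+o(1)}\rho$, and $n=n_1N\kappa$
works.

\emph{Step 2.} By Step 1, $\theta$ lies within $O(P^{-d-5})$ of a torsion point
$\theta_0$ of order $P^{o(1)}$. Let $\gq$ be the annihilator of $\theta_0$. Then
$N\gq=P^{o(1)}$ and $\OK\theta_0=\T[\gq]$. For $p\in A$, the point $\xi_p$ lies within
$O(P^{-d-5})$ of a solution $\gamma_p$ of $p\gamma_p=\theta_0$. Write
$\gamma_p=p^{-1}\theta_0+\gamma_p'$, where $p^{-1}$ is the inverse modulo $\gq$ and
$\gamma_p'\in\T[p]$.

The point $\varpi\gamma_p$ has order at most $P^{d+o(1)}$. By Step 1 it lies within
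$O(P^{-d-5})$ of a point of order $P^{o(1)}$, so it equals that point. Thus
$\varpi\gamma'_p$ has order $P^{o(1)}$ and is killed by the prime $Np$. It follows
that $\varpi\gamma'_p=0$, and so $\gamma_p'=0$. We have shown that
\begin{equation}\label{close}
\xi_p=p^{-1}\theta_0+O(P^{-d-5})\qquad(p\in A).
\end{equation}

\emph{Step 3.} Since $\Xi$ is compact and has no torsion points, \eqref{close} forces
$N\gq\to\infty$. By Brun--Titchmarsh, $A$ meets $\gg\varphi(\gq)=N\gq^{1-o(1)}$ classes
modulo $\gq$. So the points $p^{-1}\theta_0$ take $N\gq^{1-o(1)}$ values in $\T[\gq]$.

The group $\varpi\T[\gq]$ is dual to the image of $hR$ in $\OK/\gq$. Its order is at
least the additive order of $h$ modulo $\gq$, which is $\gg N\gq^{1/d}$. Hence the
points $\varpi(p^{-1}\theta_0)$ take at least $N\gq^{1/d-o(1)}$ values. These values
are $\gg1/N\gq$ apart, and by \eqref{close} they lie within $o(1/N\gq)$ of
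$\varpi\Xi$. This contradicts the thinness of $\varpi\Xi$.
\end{proof}

\subsection{The spectral measure}
Fix fundamental units $e_1,\dots,e_r$, and constants $\eta>0$ and $C\ge1$. By a
\emph{cube} we mean a set
\[
\Omega=\{u_0e_1^{n_1}\cdots e_r^{n_r}:1\le n_i\le\eta L\},\qquad u_0\in U,
\]
all of whose elements satisfy $\|u\|\le X^{1-\eta}$. For a cube $\Omega$, put
\[
B=\{x\in\OK:\|x\|\le CX\},\qquad\mathsf{D}f(x)=\E_{u\in\Omega}f(x+uh).
\]

\begin{Prop}\label{dense}
Uniformly over cubes, $\E_{x\in B}|\mathsf Df(x)|^2\to0$ as $Y\to\infty$.
\end{Prop}
\begin{proof}
Take any sequence $Y\to\infty$, with a cube for each $Y$. It suffices to show that the
limit along a non-principal ultrafilter is zero.

\emph{The Hilbert space.} Let $\alpha=x/u$, with $x\in B$ and $u\in\Omega$ uniform and
independent. On bounded families of functions on $\OK$ put
\[
(\phi,\phi')=\lim\E\,\phi(\alpha)\overline{\phi'(\alpha)},
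\]
and pass to the associated Hilbert space. Since $\|u\|=o(X)$, the shifts
$S_\beta\phi=\phi(\cdot+\beta)$ form a unitary representation of $\OK$. Also, $\alpha$
equidistributes modulo every fixed ideal. Let $\sigma$ be the spectral measure of $f$
on $\T$; its mass is at most one. The cubes form a F\o lner sequence for a subgroup of
finite index in $U$. We enlarge this subgroup by noting that
\[
U'=\langle e_1,\dots,e_r\rangle\cap R^\times
\]
has finite index in $R^\times$, and that only invariance under such a subgroup is used
in Lemma \ref{thin}. As $f$ is invariant under units, $\sigma$ is $U'$-invariant.

Let $E\subset U'$ be finite. By the F\o lner property and Cauchy--Schwarz,
\[
\lim\E_{x\in B}|\mathsf Df(x)|^2\le\big\|\E_{u\in E}S_{uh}f\big\|^2
=\int_{\widehat R}\big|\E_{u\in E}\,e^{2\pi i\langle\zeta,u\rangle}\big|^2
\,d\varpi_*\sigma(\zeta).
\]
If $\varpi_*\sigma$ is a multiple of Haar measure, the right side is at most $1/|E|$,
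and we are done. Suppose that it is not. By Lemma \ref{thin}, $\varpi_*\sigma$ gives
positive mass to a thin set.

\emph{Torsion points.} For $\xi\in\T[\gq]$ we have
\[
\sigma(\{\xi\})=\lim_{H\to\infty}
\big\|\E_{\|\beta\|\le H^2}\,e^{-2\pi i\langle\xi,\beta\rangle}S_\beta f\big\|^2.
\]
Split $f$ into classes modulo $\gq$. Proposition \ref{short}, applied to the boxes
$u^{-1}B$, shows that this limit is zero. There are countably many torsion points. So
by inner regularity there is a set $\Xi$ as in Lemma \ref{dilates} with
$\delta:=\sigma(\Xi)>0$.

\emph{Removing a prime factor.} Let $g$ be the spectral projection of $f$ to $\Xi$, so
that $(f,g)=\|g\|^2=\delta$. Let $P$ run over finitely many large powers of two. Let
$\mathcal Q$ be the set of primes in the corresponding sets $\cP_P$ that are not
exceptional in Lemma \ref{dilates}(i). We can make the smallest $P$, and then
$\cL=\sum_{p\in\mathcal Q}1/Np$, as large as we please.

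Write $\one_p$ for the indicator of $p\OK$. These indicators are independent in the
limit, so $\|(\sum_p\one_p-\cL)f\|\le\sqrt\cL$. Therefore
\begin{equation}\label{katai}
\sum_{p\in\mathcal Q}(\one_pf,\one_pg)=\delta\cL+O(\sqrt\cL).
\end{equation}
The function $\one_p$ is the average of the $Np$ characters in $\T[p]$. Hence $\one_pg$
has spectrum in $\Xi+\T[p]=p^{-1}(p\Xi)$. The translates of $\Xi$ by $\T[p]$ are
disjoint, so $\|\one_pg\|^2=\delta/Np$.

Put $f^{(p)}(\alpha)=\one_p(\alpha)f(\alpha/p)$. By stability,
$\|\one_pf-sf^{(p)}\|\le2/Np$. Let $\sigma_p$ be defined like $\sigma$, but with $B$
replaced by $\{x\in\OK:px\in B\}$. Then
$(S_{p\beta}f^{(p)},f^{(p)})=\widehat{\sigma_p}(\beta)/Np$ for all $\beta$. So
multiplication by $p$ maps the spectral measure of $f^{(p)}$ to $\sigma_p/Np$.
Consequently
\[
|(f^{(p)},\one_pg)|\le\frac{\sqrt{\delta\,\sigma_p(p\Xi)}}{Np}.
\]
Insert this into \eqref{katai} and apply Cauchy--Schwarz. For large $\cL$ we obtain
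\begin{equation}\label{lower}
\sum_{p\in\mathcal Q}\frac{\sigma_p(p\Xi)}{Np}\ge\frac{\delta\cL}2.
\end{equation}

For $p\in\cP_P$, the sets $\{x:px\in B\}$ all lie in one ball $\|x\|\ll X/P$ of
comparable volume. Let $\sigma'_P$ be the spectral measure defined with this ball.
Testing against squared moduli of trigonometric polynomials shows that
$\sigma_p\ll\sigma'_P$ as measures, with a constant depending only on $K$. By Lemma
\ref{dilates}(ii),
\[
\sum_{p\in\cP_P}\sigma_p(p\Xi)
\ll\int\#\{p\in\cP_P:\theta\in p\Xi\}\,d\sigma_P'(\theta)=o(|\cP_P|)
\qquad(P\to\infty).
\]
This contradicts \eqref{lower} once the smallest $P$ is large enough.
\end{proof}

\subsection{Proof of Theorem \ref{A}}
We now transfer Proposition \ref{dense} to the sparse set $\FB$. Write $V=V_\BB(Y)$.

\begin{Prop}\label{sparse}
Uniformly over cubes and over $\BB$, we have
$\sum_{x\in B\cap\FB}|\mathsf Df(x)|=o(YV)$.
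\end{Prop}
\begin{proof}
Recall that $\BB$ may be taken to consist of primes. Fix a large $w>Nh$, and put
$z=X^{1/(2\log w)}$. Let $\nu_t$ be $V_\BB(t)^{-1}$ times the indicator of the elements
with no factor in $\BB$ of norm at most $t$. By Mertens' theorem,
\[
\nu_w\ll\log w,\qquad\nu_z\ll L,\qquad\one_{\FB}\ll(V\log w)\,\nu_z.
\]
Put $\varkappa=(\nu_z-\nu_w)\one_B$. We claim that
\begin{equation}\label{claim}
\Big|\sum_x\varkappa(x)|\mathsf Df(x)|^2\Big|\ll Yw^{-1/30}+o_w(Y).
\end{equation}
Together with Proposition \ref{dense}, this gives
\[
\sum_{x\in B\cap\FB}|\mathsf Df(x)|^2\ll YV\big(w^{-1/30}\log w+o_w(1)\big).
\]
Letting $w\to\infty$, the proposition follows from Cauchy--Schwarz and \eqref{upper}.

\emph{Reduction to $6$-cycles.} Expand the square in \eqref{claim} and substitute
$y=x+uh+u'h$. The sum becomes
\[
\sum_y\E_{u,u'\in\Omega}\,\varkappa(y-uh-u'h)\,f(y-u'h)\overline{f(y-uh)},
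\]
and only $O(Y)$ values of $y$ contribute. For each $y$, the average is bounded by
$|\Omega|^{-1}$ times the operator norm of the real symmetric matrix
$(\varkappa(y-uh-u'h))_{u,u'}$. That norm is at most the sixth root of the trace of the
sixth power of the matrix. By H\"older's inequality, it remains to prove
\begin{equation}\label{cycle}
\E_{u_1,\dots,u_6\in\Omega}\Big|\sum_y\prod_{i=1}^6\varkappa(y+t_i)\Big|
\ll Yw^{-1/5}+o_w(Y),\qquad t_i=-h(u_i+u_{i+1}),
\end{equation}
where the indices are taken modulo $6$.

Let $\Delta$ be the product of the non-zero differences $t_i-t_j$, $i<j$, and put
\[
\lambda=\sum_{\gp\mid\Delta,\ N\gp>w}\frac1{N\gp}.
\]
Since $N\Delta\le Y^{O(1)}$, the primes of norm greater than $L^2$ contribute $O(1/L)$
to $\lambda$. In particular $e^\lambda\ll\log L$.

\emph{Distinct shifts.} Suppose that the $t_i$ are distinct. Write $\nu_z=\nu_w\nu'$,
where $\nu'$ involves the primes of $\BB$ with norm in $(w,z]$. The cutoffs $\one_B$
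restrict $y$ to a convex set. Split $y$ into classes modulo the period of $\nu_w$,
expand $\prod_i(\nu'(y+t_i)-1)$, and apply Lemma \ref{sieve} with $k=\log w$. The term
indexed by $I\subset\{1,\dots,6\}$ has density
\[
(1+O(1/w))\prod_{\gp\in\BB,\ w<N\gp\le z}
\Big(1-\frac{n_{\gp,I}}{N\gp}\Big)\Big(1-\frac1{N\gp}\Big)^{-|I|}
=1+O(w^{-1}+e^{C_1\lambda}-1).
\]
Here $n_{\gp,I}$ is the number of classes occupied by the $t_i$ with $i\in I$, which
equals $|I|$ unless $\gp\mid\Delta$, and $C_1$ is an absolute constant. The main terms
cancel, so
\begin{equation}\label{distinct}
\sum_y\prod_i\varkappa(y+t_i)\ll Y(\log w)^6(w^{-1}+e^{C_1\lambda}-1)+o_w(Y).
\end{equation}

To average this, add the primes to $\lambda$ one at a time, in order of increasing
norm. By Mertens' theorem,
\[
e^{C_1\lambda}-1\ll\sum_{\gp\mid\Delta,\ w<N\gp\le L^2}
\frac{(\log N\gp)^{C_1}}{N\gp}+o(1).
\]
Each form $(t_i-t_j)/h$ contains some variable $u_l$ with coefficient $\pm1$. Fix
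everything except the exponent of $e_1$ in $u_l$. We see that $\gp\mid\Delta$ has
probability $\ll1/m_\gp+1/L$, where $m_\gp$ is the order of $e_1$ modulo $\gp$.

The primes with $m_\gp\le m$ divide $\prod_{k\le m}(e_1^k-1)$, so there are $O(m^2)$ of
them. In the range $Z<N\gp\le2Z$, separate the primes according to whether
$m_\gp\le Z^{1/3}$. This gives $\sum1/(m_\gp N\gp)\ll Z^{-1/3}$ over that range. Hence
the mean of $e^{C_1\lambda}-1$ is $O(w^{-1/4})+o(1)$. So the contribution of
\eqref{distinct} to \eqref{cycle} is acceptable.

\emph{Coinciding shifts.} Suppose that the $t_i$ take exactly $6-m$ values, with
$m\ge1$. Bound $|\varkappa|$ by $\nu_z+\nu_w$. Each repeated factor costs $O(L)$, and
Lemma \ref{sieve} applies to the remaining factors. Thus the sum over $y$ is
\[
\ll_wYL^m(\log L)^{O(1)}.
\]
A given pattern of coincidences imposes $m$ linear equations on $u_1,\dots,u_6$. The
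only linear relation among the six forms $u_i+u_{i+1}$ is their alternating sum, which
involves all six of them. So these equations have rank $m'=m$ if $m\le2$, and
$m'\ge m-1$ in general. In every case $2m'\ge m+1$. Since $r\ge2$, we have
$|\Omega|\gg L^2$. The pattern therefore has probability at most
$|\Omega|^{-m'}\ll L^{-m-1}$, and it contributes $o_w(Y)$. This proves \eqref{cycle}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{A}]
Only principal ideals of norm at most $Y$ contribute, and each has $O(L^r)$ generators
with $M(\alpha)\le Y$. Fix $\vep>0$. By \eqref{upper}, the ideals of norm less than
$\vep Y$ contribute $O(\vep YL^rV)$.

For each remaining ideal choose a balanced generator $x$. It lies in $B$ for a suitable
$C=C(K)$. The generators are the elements $\alpha=x/u$ with $u\in U$, and
\[
f(\alpha+h)=f(x+uh),\qquad M(\alpha)=Nx\prod_{|\alpha_v|<1}|\alpha_v|^{-d_v}.
\]
For large $Y$, the condition $M(\alpha)\le Y$ therefore holds if
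$\|u\|\le X^{1-\eta}$, and it fails unless $\|u\|\ll_\vep X$.

In terms of the exponents of $e_1,\dots,e_r$, the set $\{\|u\|\le e^t\}$ is a fixed
simplex dilated by $t$, once for each root of unity. So there are $O_\eta(1)$ disjoint
cubes, independent of $x$, which contain all the units with $M(x/u)\le Y$ apart from
$O(\eta L^r)$ of them. By \eqref{upper}, the omitted units contribute $O(\eta YL^rV)$.
By Proposition \ref{sparse}, each cube contributes $o(YL^rV)$. Now let $\eta\to0$ and
$\vep\to0$.

It remains to check that the M\"obius and Liouville functions satisfy Definition
\ref{stable}. Both are stable, with $s=-1$. For the zero mean condition write
$\alpha\OK=\gd\mathfrak c$, where $\gd$ is composed of primes dividing $\gq$ and
$\mathfrak c$ is coprime to $\gq$. For fixed $\gd$, the number of generators
$\alpha\equiv b\bmod\gq$ in $\cA_\gq$ is bounded and depends only on the ray class of
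$\mathfrak c$ modulo $\gq$. Both functions have mean zero in each ray class, by the
prime ideal theorem for ray classes. Since $\sum_\gd1/N\gd$ converges, the condition
follows.
\end{proof}

\section{From $\BB$-free integers to prime elements}\label{primes}
Take $\BB=\{\gp:N\gp\le\sqrt Y\}$. Then $V_\BB(Y)\asymp1/L$, and every prime ideal of
norm greater than $\sqrt Y$ is $\BB$-free. The other prime ideals account for
$O(\sqrt Y\,L^r)$ elements. So for every stable family $f$ of zero mean and every set
$\cS$ of prime ideals, Theorem \ref{A} gives
\begin{equation}\label{final}
\sum_{\pi\in\Pi_\cS(Y)}f(\pi+h)=o(YL^{r-1}).
\end{equation}
The case $f=\mu$ is Theorem \ref{B}.

\begin{proof}[Proof of Theorem \ref{C}]
(i) Let $c_\gd\in\{\pm1\}$ be the sign of the expression inside the absolute value, and
put
\[
f_Y(\ga)=\sum_{\gd\in\mathcal D}c_\gd\Big(\one_{\gd\mid\ga}-\frac1{N\gd}\Big).
\]
An ideal of norm at most $Y^2$ has $O_\theta(1)$ divisors in $\mathcal D$, and
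$\sum_{\gd\in\mathcal D}1/N\gd\ll_\theta1$. So a constant multiple of $f$ is stable,
with $s=1$. By \eqref{weber}, the sum in the zero mean condition is
\[
\ll Y^{1-1/d}+\sum_{N\gd\le Y^{1-\theta}}(Y/N\gd)^{1-1/d}\ll Y^{1-\theta/d}.
\]
Now apply \eqref{final}.

(ii) Let $f_Y$ be the indicator of the ideals with no prime factor of norm greater than
$Y^{1/\tau}$, minus $\varrho(\tau)$. This family is stable, with $s=1$. The indicator
equals $\sum_{\gd\mid\ga}\mu(\gd)$, where $\gd$ runs over the ideals all of whose prime
factors have norm greater than $Y^{1/\tau}$. By the sieve, there are $O(1+Z/L)$ such
ideals of norm at most $Z$. So the error terms in \eqref{weber} add up to $O(Y/L)$.

By the prime ideal theorem, the sum of $\mu(\gd)/N\gd$ over those $\gd$ with
$N\gd\le cY$ tends to
\[
1+\sum_{k\ge1}\frac{(-1)^k}{k!}
\int_{\substack{t_1,\dots,t_k\ge1\\ t_1+\dots+t_k\le\tau}}
\frac{dt_1\cdots dt_k}{t_1\cdots t_k}=\varrho(\tau).
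\]
Hence $f$ has zero mean, and \eqref{final} applies.
\end{proof}

\end{document}
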